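\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dens}{dens}
\newcommand{\smin}{\mathrm{sl}_{\min}}

\begin{document}

\title[Ranks in abelian extensions]{Ranks of abelian varieties and Honda's conjecture for abelian extensions of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic zero whose simple factors each depend on at least three moduli. We prove that the rank of $A(L)$ is at most a constant times $[L:K]$ for all finite abelian extensions $L/K$, whatever their ramification. In particular, the quadratic twists of $A$ have bounded rank. The main step is to show that the branch locus of a twist of large rank is almost everywhere tangent to a foliation of codimension at most two.
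\end{abstract}

\maketitle

\section{Introduction}

\noindent
Since the work of Frey and Jarden \cite{FJ}, abelian varieties have been known to acquire infinite rank over many infinite algebraic extensions. Fehm and Petersen \cite{FP} prove that this happens over every ample field $F$ that is not algebraic over a finite field. Applied to twists, their theorem says that for $A\neq0$ every character of $\Gal(F)$ occurs in $A(\tilde F)\otimes\CC$ with infinite multiplicity. Over a finitely generated field $K$ all these multiplicities are finite, and one would like to know how fast the rank can grow on the way from $K$ to such an $F$.

For a number field $K$, Honda \cite{Honda} conjectured in 1960 that there is a constant $c$ with $\rk A(L)\le c\,[L:K]$ for all finite extensions $L/K$. This is open already for quadratic extensions, where it asserts that the quadratic twists of $A$ have bounded rank; see \cite{Pasten} for a conditional result. Over function fields of positive characteristic the analogous statement is false \cite{TS}. Over function fields of characteristic zero, the classical bound of Ogg and Shafarevich grows linearly with the degree of the branch locus, and so do the bounds of \cite{CL,Kloosterman} for twists over $\CC(x,y)$. Recently Dolce and Tropeano \cite{DT} bounded the rank, modulo constant points, in the abelian extensions with a {\em fixed} branch locus.

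In this work we allow the branch locus to vary. By a {\bf factor} of $A$ we mean a simple isogeny factor $B$ of $A_{\tilde K}$. For a subfield $k_0$ of $K$, there is a smallest algebraically closed field between $k_0$ and $\tilde K$ over which $B$ is defined. Its transcendence degree over $k_0$ is the {\bf number of moduli} of $B$ over $k_0$. In characteristic zero this is an isogeny invariant, cf.~\cite[Lemma 2.1]{FP}. We prove (see Section \ref{sec:main}):

\begin{Theorem}\label{Main}
Let $K/k_0$ be a finitely generated extension of fields of characteristic zero, and let $A/K$ be an abelian variety each of whose factors has at least three moduli over $k_0$. Then there is a constant $c$ such that every character of $\Gal(K)$ has multiplicity at most $c$ in $A(\tilde K)\otimes\CC$. In particular,
$$
\rk A(L)\le c\,[L:K]
$$
for every finite abelian extension $L/K$.
\end{Theorem}

This applies, for example, to the Jacobian of the generic curve of genus two, which has infinite rank over the maximal abelian extension. With more moduli the same method handles non-abelian extensions:

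\begin{Theorem}\label{Degree}
Let $K/k_0$ be as above and let $d\ge2$. If each factor of $A/K$ has more than $d(d-1)$ moduli over $k_0$, then $\rk A(L)$ is bounded as $L$ runs through all extensions of $K$ of degree at most $d$.
\end{Theorem}

Differentiation with respect to the moduli of $A$ goes back to Manin \cite{Manin}. Pirola \cite{Pirola} used a variation of moduli to show that a very general abelian variety of dimension at least three contains no hyperelliptic curve. We consider Manin's maps of all orders at once and compare two estimates for the degree of a bundle of jets, in the spirit of the multiplicity estimates of \cite{BB}. The comparison shows that, for a twist of very large rank, the abelian logarithms satisfy differential equations with finitely many characteristic directions, and that the branch locus has to follow these directions. A monodromy argument along the resulting foliation then bounds the rank.

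The proof does not reach number fields or abelian varieties with fewer than three moduli, and it gives no explicit value for $c$. Section \ref{sec:app} contains some applications.

\section*{Notation}

\noindent
From now on all fields have characteristic zero. We write $\tilde K$ for the algebraic closure of $K$ and $\Gal(K)$ for its absolute Galois group. Representations and characters of $\Gal(K)$ are complex and have open kernel. A {\bf model} of a finitely generated extension $F/\CC$ is a sufficiently small smooth variety with function field $F$. A {\bf connection} over $F$ is a finite-dimensional $F$-vector space with an integrable connection with regular singularities; it corresponds to a local system on a model. A {\bf foliation} on $F$ is an $F$-subspace $\mc D\subseteq\Der(F/\CC)$ closed under brackets. Its field of constants $F^{\mc D}$ has transcendence degree at most $\operatorname{codim}\mc D$ over $\CC$. For a vector bundle $\mc E$ on a smooth projective curve, $\smin(\mc E)$ is the least slope of a non-zero quotient bundle.

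\section{Monodromy along foliations}\label{sec:fol}

\noindent
This section collects what we need about the restriction of a connection to a foliation whose leaves need not be algebraic.

{\em Throughout this section, $F$ is a finitely generated extension of $\CC$.}

Let $M$ be a connection and $\mc D$ a foliation. The intrinsic Galois group of $M$ along $\mc D$ is the stabilizer in $\mathrm{GL}(M)$ of all $\mc D$-stable subspaces of all tensor constructions on $M$, see \cite{Katz}. Its Lie algebra is a $\mc D$-stable subspace of $\End_F(M)$, whose formation commutes with algebraic extensions of $F$. We denote by
$$
\mf h\subseteq\mf n\subseteq\mf g\subseteq\End_F(M)
$$
the Lie algebras attached to $\mc D$, to $\Der(F/F^{\mc D})$ and to $\Der(F/\CC)$. The last two correspond to the algebraic monodromy groups of a general fibre of the fibration defined by $F^{\mc D}$, and of a model of $F$. In particular $\mf n$ is an ideal of $\mf g$.

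The proof of the following lemma is an adaptation of the proof of the Ax--Schanuel theorem in \cite{BCFN}.

\begin{Lemma}\label{codim}
The codimension of $\mf h\cap[\mf n,\mf n]$ in $[\mf n,\mf n]$ is at most $\operatorname{codim}\mc D$.
\end{Lemma}

\begin{proof}
We work over $\tilde F$, where the field $C$ of constants of $\mc D$ is the algebraic closure of $F^{\mc D}$, and use Picard--Vessiot theory \cite{vdPS}. The quotient of a Picard--Vessiot ring for $\Der(\tilde F/C)$ by a maximal $\mc D$-stable ideal is a Picard--Vessiot ring for $\mc D$. An $\tilde F$-point of this quotient trivializes both torsors. It gives a basis of $M$ in which $\mf h$ and $\mf n$ are defined over $C$, and in which the connection matrix $\Omega$ maps $\Der(\tilde F/C)$ to $\mf n$ and $\mc D$ to $\mf h$. In this basis every $\mc D$-stable subspace of $\End(M)$ is defined over $C$ and stable under $\mf h$.

Put $\mf k=\mf h+\Omega(\Der(\tilde F/C))$. Then $\dim\mf k/\mf h\le\operatorname{codim}\mc D$. Integrability reads
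$$
\partial\Omega(\partial')+[\Omega(\partial),\Omega(\partial')]=\partial'\Omega(\partial)+\Omega([\partial,\partial']).
$$
Taking $\partial\in\mc D$ shows that $\mf k$ is $\mc D$-stable. Hence $\mf k$ is defined over $C$ and $[\mf h,\mf k]\subseteq\mf k$. The same identity now gives $[\Omega(\partial),\Omega(\partial')]\in\mf k$ for all $\partial,\partial'$, so $\mf k$ is a Lie algebra. Since $\Omega$ takes values in $\mf k$, the smallest algebraic Lie algebra containing $\mf k$ is $\mf n$. Therefore $[\mf n,\mf n]=[\mf k,\mf k]\subseteq\mf k$ by \cite[7.9]{Borel}.
\end{proof}

Let $A/F$ be an abelian variety whose algebraic monodromy group is connected. This group is semisimple \cite[4.2.9]{HodgeII}. Each irreducible quotient $V$ of the local system $H_1(A,\CC)$ carries a complex variation of Hodge structure, unique up to renumbering, and the isotypic decomposition respects Hodge structures \cite[1.13]{Deligne87}. We call $V$ {\bf indefinite} if it has two Hodge types; otherwise it is unitary.

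Let $V$ be indefinite, and let $H\subseteq H^1_{\rm dR}(A/F)$ be the connection dual to $V$. The multiplicity space of $V$ has only one Hodge type, so $H$ is a subvariation. The space $\omega\subseteq H$ of invariant differentials satisfies $0\ne\omega\neq H$.

\begin{Lemma}\label{special}
There is at most one foliation $\mc D$ of codimension one such that $\omega$ lies in a proper $\mc D$-stable subspace of $H$.
\end{Lemma}

\begin{proof}
As $H$ is irreducible, $\omega$ is not stable under all derivations. So it suffices to show that $\omega$ is stable under any such $\mc D$. Take $M=H$ and extend scalars to $\tilde F$.

Write $\mf g=\bigoplus\mf g_i$ with $\mf g_i$ simple, and accordingly $H=\bigotimes H_i$. At a very general point the Hodge cocharacter normalizes the monodromy group \cite[Theorem 1]{Andre}, so its derivative is a scalar plus $\sum h_i$ with $h_i\in\mf g_i$. It has exactly two eigenvalues, hence exactly one $h_i$ is non-zero, say $h_1$. Thus $H=H_1\otimes H'$ and $\omega=\omega_1\otimes H'$.

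Suppose that $\mf g_1\not\subseteq\mf n$. Then $F^{\mc D}\neq\CC$, so $\mc D=\Der(F/F^{\mc D})$, and $\End(H_1)$ has finite monodromy on the fibres. By the theorem of the fixed part \cite[4.1.2]{HodgeII}, its Hodge filtration is constant along the fibres. The smallest step of this filtration is $\Hom(H_1/\omega_1,\omega_1)$, and applying it to $H$ gives $\omega$. Hence $\omega$ is $\mc D$-stable.

Suppose that $\mf g_1\subseteq\mf n$. By Lemma \ref{codim}, $\mf b=\mf h\cap\mf g_1$ has codimension at most one in $\mf g_1$. Now $\omega$ generates $H$ under $\mf g_1$ but not under $\mf b$. So the codimension is one, which forces $\mf g_1\cong\mf{sl}_2$ with $\mf b$ a Borel subalgebra. Since $h_1$ has two eigenvalues, $\dim H_1=2$, and $\mf b$ must stabilize the line $\omega_1$. Hence $\omega=[\mf b,\mf b]H$, and this is $\mc D$-stable because $\mf b$ is.
\end{proof}

We call a foliation as in Lemma \ref{special} {\bf exceptional}. The next statement plays the role of Manin's theorem of the kernel.

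\begin{Proposition}\label{kernel}
Let $U$ be an irreducible connection with finite monodromy, let $\Lambda=H\otimes U$, and let
$$
0\to F^m\to N\to\Lambda\to0
$$
be an extension of connections whose $m$ classes in $\mathrm{Ext}^1(\Lambda,F)$ are linearly independent over $\CC$. Let $\mc D$ be a foliation on a finite extension $F'/F$ such that no factor of $A$ is defined over the algebraic closure of $F'^{\mc D}$. Then every $\mc D$-stable subspace $N'\subseteq N_{F'}$ with non-zero image in $\Lambda_{F'}$ has dimension at least $m-\operatorname{codim}\mc D$.
\end{Proposition}

\begin{proof}
Take $M=N$. The monodromy group of $H$ is connected and that of $U$ is finite, so $\Lambda$ is irreducible. Let $\mf u=\Hom_F(\Lambda,F^m)$. The subconnection $\mf g\cap\mf u$ of $\mf u=\Lambda^\vee\otimes\CC^m$ has the form $\Lambda^\vee\otimes W_0$. If a non-zero linear form on $\CC^m$ vanished on $W_0$, the corresponding push-out of $N$ would have reductive monodromy group and would split. Hence $\mf u\subseteq\mf g$.

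Now extend scalars to $F'$. By the hypothesis on $\mc D$ and the theorem of the fixed part, $\mf n$ has no invariants on $H$. It therefore acts on $\mf u$ semisimply and without invariants, so $\mf u=[\mf n,\mf u]$. As $\mf n$ is an ideal, we get $\mf u\subseteq\mf n$ and then $\mf u\subseteq[\mf n,\mf n]$. By Lemma \ref{codim}, $\mf h\cap\mf u$ has codimension at most $\operatorname{codim}\mc D$ in $\mf u$. If $v\in N'$ has non-zero image in $\Lambda_{F'}$, then $\mf uv=F'^m$ and $(\mf h\cap\mf u)v\subseteq N'$.
\end{proof}

\section{Manin's maps for twists}\label{sec:manin}

\noindent
In this section we recall Manin's maps and show that, in a suitable normalization, they have no poles along the branch locus.

{\em Throughout Sections \ref{sec:manin}--\ref{sec:dir}, $k$ is the algebraic closure of $\CC(t_2,\dots,t_n)$, and $K$ is a finite extension of $k(t_1)$, the function field of a smooth projective $k$-curve $\Gamma$. We fix a semistable abelian variety $A/K$ with connected algebraic monodromy group, and an indefinite quotient $V$ of $H_1(A,\CC)$.}

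Any finite amount of data over $K$ descends to a subfield finitely generated over $\CC$, and we apply the notions of Section \ref{sec:fol} in this way. Let $\omega\subset H$ be as there and put $r=\dim H$. The derivations $\partial_a=\partial/\partial t_a$ form a basis of $\Der(K/\CC)$. Let $D=K[\partial_1,\dots,\partial_n]$ be the ring of differential operators.

Let $\Sigma\subset\Gamma$ be the finite set consisting of the poles and ramification points of $t_1$ and the points of bad reduction of $A$. For $x\notin\Sigma$ the $\partial_a$ preserve $\mc O_x$. If $w$ is a uniformizer at $x$, then
$$
\eta_x(\delta)=(\delta w)(x)\in k
$$
is a linear form on $\sum_a\mc O_x\partial_a$, with $\eta_x(\partial_1)\ne0$. We say that $\delta$ is {\bf tangent} at $x$ if $\eta_x(\delta)=0$, that is, if $\delta$ preserves the maximal ideal. On a model, $x$ is a divisor and $\eta_x$ is its conormal direction.

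The de Rham cohomology of the abelian scheme over $\Gamma\setminus\Sigma$ gives a lattice $\mc H\subset H$ that is stable under the $\partial_a$, and $\omega$ gives a subbundle of $\mc H$. We extend both to $\Gamma$ in some fixed way.

Let $\rho$ be an irreducible representation of $\Gal(K)$, factoring through a finite group $G=\Gal(L/K)$. The points outside $\Sigma$ where $\rho$ is ramified are its {\bf branch points}, and $b(\rho)$ is their number. Put
$$
U=(L\otimes\rho^\vee)^G,\qquad \mc U=(\mf d_{L/K}^{-1}\otimes\rho^\vee)^G,
$$
where $\mf d_{L/K}$ is the different. Then $U$ is a connection and $\mc U$ is a vector bundle on $\Gamma$, dual to $(\mc O_L\otimes\rho)^G$. The completion of $\mc U$ at a point has a basis of elements $w^{-\alpha}v$, where $v$ is an eigenvector of inertia and $\alpha\in[0,1)$. The degree of $\mc U$ is the sum of all these $\alpha$. We shall need inequalities of the form
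\begin{equation}\label{slope}
\smin(\mc U)\ge b(\rho)/\kappa-g(\Gamma).
\end{equation}

\begin{Lemma}\label{positive}
\begin{enumerate}
\item If $\chi$ is a character, then $\chi$ or $\bar\chi$ satisfies \eqref{slope} with $\kappa=2$.
\item If $d\ge2$ and $\rho$ occurs in a permutation representation of degree at most $d$, then $\rho$ satisfies \eqref{slope} with $\kappa=d(d-1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) At a branch point the exponents of $\chi$ and $\bar\chi$ add up to $1$.

(2) We may assume that $\rho$ is non-trivial. By Riemann--Roch, $\mc U^\vee=(\mc O_L\otimes\rho)^G$ contains a line bundle $\mc A$ with $\deg\mc A\ge-\smin(\mc U)-g(\Gamma)$. The coordinates of this inclusion in the permutation representation are sections of the pull-back of $\mc A^{-1}$, permuted by $G$ and spanning a copy of $\rho^\vee$. Let $f_1,\dots,f_e$ be the distinct ones, so $2\le e\le d$. At a branch point inertia moves some $f_h$. Hence the non-zero section $\prod_{h\ne h'}(f_h-f_{h'})$ of $\mc A^{-e(e-1)}$ vanishes there, and $b(\rho)\le-d(d-1)\deg\mc A$.
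\end{proof}

Put $\Lambda=H\otimes U$, a simple $D$-module, and $E=\omega\otimes U$, with lattice $\mc E=\omega\otimes\mc U$. At $x\notin\Sigma$ the completion of $\mc H\otimes\mc U$ is the direct sum of a part with $\alpha=0$, which is stable under the $\partial_a$, and a part $\mc L_x$ with $\alpha>0$. The projection $\Lambda\to\mc L_x[1/w]$ is $D$-linear; we call it the {\bf ramified component}. For $h\in\mc H_x$, $j\geq0$ and $\delta$ regular at $x$ we have
\begin{equation}\label{pole}
\delta(h\otimes w^{-\alpha-j}v)\equiv-(\alpha+j)\,\eta_x(\delta)\;h\otimes w^{-\alpha-j-1}v \pmod{w^{-j}\mc L_x}.
\end{equation}
So a tangent derivation preserves $w^{-j}\mc L_x$, and any other one raises the pole order by exactly one.

Let $P=D\otimes_KE$ and let $R$ be the kernel of the natural surjection $P\to\Lambda$. Let $\mc P_j\subset P$ be the coherent $\mc O_\Gamma$-module generated by the $\partial^\beta s$, where $|\beta|\le j$ and $s$ is a local section of $\mc E$.

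An element $y=\sum y_h\otimes v_h$ of $(A(L)\otimes\rho)^G$ has a multivalued logarithm
$$
z_y(\theta\otimes u)=\sum_h\langle u,v_h\rangle\int_0^{y_h}\theta\qquad(\theta\in\omega,\ u\in U),
$$
which extends $D$-linearly to $P$. Its branches differ by periods, that is, by local solutions of $\Lambda$, and these vanish on $R$. By \cite{Manin} (equivalently, by the algebraicity of the Gauss--Manin connection on relative cohomology), $z_y$ restricts to a $D$-linear map
$$
\lambda_y\colon R\to K,
$$
which depends linearly on $y$. The monodromy of $z_y$ is the Kummer class $c_V(y)\in H^1(V\otimes\rho)$, where we take the direct limit of cohomology groups over all models. The solutions of the push-out of $0\to R\to P\to\Lambda\to0$ along $\lambda_y$ are spanned by $z_y$ and the periods. Hence {\em this push-out does not split if $c_V(y)\ne0$.}

\begin{Lemma}\label{integral}
For each $j$ there is a constant $c_j$, independent of $\rho$ and $y$, such that $\lambda_y(R\cap\mc P_j)\subseteq\mc O_\Gamma(c_j\Sigma)$.
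\end{Lemma}

\begin{proof}
We work near a general point of the divisor $x$ on a model, and near a point above it on the corresponding $G$-cover. Any branch of $z_y$ can be used to compute $\lambda_y$.

If $x\notin\Sigma$, the $y_h$ extend to sections of an abelian scheme, so they have holomorphic logarithms on the cover. Averaging over the inertia group gives a holomorphic invariant logarithm of $y$. For this branch and $s\in\mc E_x$, the function $z_y(s)$ is an inertia-invariant element of the inverse different, hence holomorphic on the base. So are its derivatives.

If $x\in\Sigma$, then by semistability a multiple of each $y_h$ extends to a section of the semi-abelian model of $A$. Thus $y_h$ has a logarithm that is the sum of a holomorphic term and a rational multiple of a period. Periods are $O(|\log|w||)$ on sectors. Hence for $s\in\mc E_x$ we have $z_y(s)=O(|w|^{-c})$ on sectors, with $c$ independent of $\rho$ and $y$. The $\partial_a$ have poles of fixed order along $x$, and Cauchy's estimates give the claim.
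\end{proof}

\section{Counting jets}\label{sec:jets}

\noindent
Here we prove the inequality on which the paper rests. It is asymptotic, so we first fix some conventions.

{\em In this section and the next, $\kappa$ is a positive integer and $(\rho_i)$ is a sequence of irreducible representations of a fixed dimension $\nu$ that satisfy \eqref{slope}, with $b_i=b(\rho_i)\to\infty$. For each $i$ we are given a finite-dimensional space $W_i\subseteq(A(\tilde K)\otimes\rho_i)^{\Gal(K)}$ on which $c_V$ is injective, with $\dim W_i\to\infty$.}

We fix a non-principal ultrafilter and drop the index $i$. Assertions are meant to hold for almost all $i$, limits are taken along the ultrafilter, and orders of differentiation do not depend on $i$. A divisor is {\bf negligible} if it is effective of degree $o(b)$. A set $X$ of branch points has {\bf density} $\dens(X)=\lim|X|/b$.

An element of $\tilde K$ is {\bf small} if it has bounded degree over $K$ and height $o(b)$. The small elements form an algebraically closed field, stable under the $\partial_a$. A non-zero small element has negligible zeros and poles. Finitely many small elements generate an extension of bounded degree with negligible discriminant, which we call a {\bf small extension}.

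Let $I=\bigcap_{y\in W}\ker\lambda_y$ and $N=P/I$. By Section \ref{sec:manin} there is an exact sequence
\begin{equation}\label{ext}
0\to K^{\dim W}\to N\to\Lambda\to0
\end{equation}
whose classes are linearly independent. The following facts hold.
\begin{enumerate}
\item[(I)] $\smin(\mc E)\ge b/\kappa-o(b)$, and subsheaves of $\mc H\otimes\mc U$ have degree at most $O(b)$.
\item[(II)] For each $j$ there is a negligible $Z$ such that all $\lambda_y$ map $R\cap\mc P_j$ to $\mc O(Z)$.
\item[(III)] The set $\Sigma$ is negligible, and outside it $\Lambda$ has the local form \eqref{pole}. Along $\Sigma$, the poles of the image of $\mc P_j$ relative to $\mc H\otimes\mc U$ are negligible.
\end{enumerate}
They persist when we pull everything back to a small extension and add its ramification points to $\Sigma$, because degrees and minimal slopes are multiplied by the degree of the extension, and so is $b$ up to $o(b)$. We pass to small extensions without changing notation.

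Let $\mc D$ be a {\bf small foliation}, that is, one with a basis $\delta_1,\dots,\delta_e$ whose coefficients are small. Taking this basis in reduced echelon form, we may assume that the $\delta_a$ commute. Let $\mc B\subset D$ be a $K$-bimodule containing $1$ that is spanned on the left by finitely many operators $Q$ with small coefficients.

Let $\mc N_j\subset N$ be the coherent module generated by the $\delta^\beta Qs$, with $|\beta|\le j$ and $s$ a local section of $\mc E$. Let $N_j$ be its generic fibre, $G_j=N_j/N_{j-1}$, and $\mc G_j$ the vector bundle that is the image of $\mc N_j$ in $G_j$. Let $\tau_j(x)$ be the length at $x$ of the torsion of $\mc N_j/\mc N_{j-1}$, and put
$$
g_j=\lim\frac{\deg\mc G_j}{b},\qquad\tau_j=\lim\frac1b\sum_x\tau_j(x).
$$
Boldface letters denote ultraproducts. Then $\mathbf G=\bigoplus_j\mathbf G_j$ is a graded module over $\mathbf K[T_1,\dots,T_e]$, finitely generated in degree zero, where $T_a$ acts through $\delta_a$. The geometric points $\xi$ of its projective support are the {\bf characteristic directions} of $(\mc D,\mc B)$. They are linear forms on $\mc D$, up to scalars.

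A branch point $x$ is {\bf transversal} if $\eta_x|_{\mc D}\neq0$. We call $(\mc D,\mc B)$ {\bf full} if there is an integer $c\ge0$ such that, at all but $o(b)$ transversal branch points, the ramified components of $\mc N_0$ generate exactly $w^{-c}\mc L_x$.

\begin{Proposition}\label{count}
\begin{enumerate}
\item For large $j$, $\dim G_j$ is a constant $\mu$. Moreover $\sum_{j\le J}\tau_j=O(J)$.
\item There are finitely many characteristic directions, and they are small.
\item Pass to a small extension over which they are rational. Let $X_\xi$ be the set of transversal branch points where $\eta_x|_{\mc D}$ is proportional to the reduction $\xi(x)$. If $(\mc D,\mc B)$ is full and $\mu>0$, then $\dens(X_\xi)\ge1/\kappa$ for some $\xi$.
\end{enumerate}
\end{Proposition}

\begin{proof}
{\sc Proof of (1).} Let $\gamma=\lim b^{-1}\sum\rk\mc L_x\le r\nu$, the sum being over the transversal branch points. By (II), the kernel of $\mc N_J\to\Lambda$ embeds in $\mc O(Z)^{\dim W}$ with $Z$ negligible. Its rank is bounded, so its degree is at most $o(b)$.

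Let $c'$ be the largest order of an operator $Q$. By (III), up to a negligible twist, the image of $\mc N_J$ in $\Lambda$ lies in the lattice obtained from $\mc H\otimes\mc U$ by replacing $\mc L_x$ with $w^{-c'-J}\mc L_x$ at the transversal branch points and with $w^{-c'}\mc L_x$ at the other ones. Since $\deg\mc N_J=\sum_{j\le J}(\deg\mc G_j+\sum_x\tau_j(x))$, there is a constant $C$ with
\begin{equation}\label{upper}
\sum_{j\le J}(g_j+\tau_j)\le\gamma J+C\qquad\text{for all }J.
\end{equation}

The $\delta^\beta Q$ with $|\beta|\le j$ span a bimodule. Choose a basis $B_1,B_2,\dots$ of it, consisting of small linear combinations of these operators, arranged by increasing order and with independent symbols in each order. For $f\in K$, the commutator $[B_h,f]$ lies in the span of $B_1,\dots,B_{h-1}$. Hence the lattice $\mc A\subset P$ generated by the $B_hs$ has a filtration by subbundles whose quotients contain $\mc E$ with finite index. Thus $\smin(\mc A)\ge\smin(\mc E)$. For a negligible $Z$ there is a generically surjective map $\mc A(-Z)\to\mc G_j$, so (I) gives
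\begin{equation}\label{lower}
g_j\ge(\dim G_j)/\kappa.
\end{equation}
By \eqref{upper} and \eqref{lower}, the Hilbert polynomial of $\mathbf G$ is constant and $\sum_{j\le J}\tau_j=O(J)$.

\smallskip
{\sc Proof of (2).} By (1) the support is finite, with multiplicities $\mu_\xi$ adding up to $\mu$. For large $j$ consider
$$
\Phi_j(u)=\det\Big(\sum_a u_aT_a\colon\mc G_j\to\mc G_{j+1}\Big).
$$
This is a non-zero form in $u_1,\dots,u_e$, proportional to $\Phi=\prod_\xi\xi(u)^{\mu_\xi}$. Its coefficients are global sections of $\det\mc G_j^{-1}\otimes\det\mc G_{j+1}$. Let $Z_j$ be their common zero divisor and $\varepsilon_j=\lim\deg Z_j/b$. Let $h$ be the limit of the projective height of $\Phi$ divided by $b$. Then
$$
g_{j+1}-g_j=h+\varepsilon_j.
$$
So $(g_j)$ is eventually non-decreasing, and it has bounded averages by \eqref{upper}. It therefore converges, which gives $h=0$ and $\varepsilon_j\to0$. Hence $\Phi$ and its linear factors are small.

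\smallskip
{\sc Proof of (3).} Let $x\notin Z_j$ be a transversal branch point. Discarding $o(b)$ points, we may assume that the $\delta_a$ are regular at $x$, that the $\xi(x)$ are distinct, and that the fullness condition holds at $x$. By \eqref{pole} and Nakayama's lemma, the ramified components of $\mc N_j$ generate $w^{-c-j}\mc L_x$. So $\mc N_{j+1}/\mc N_j$ maps onto the $k$-vector space $w^{-c-j-1}\mc L_x/w^{-c-j}\mc L_x$. Dividing by the image of the torsion, we obtain a quotient $S$ of the fibre $\mc G_{j+1}(x)$ with
$$
\dim S\ge\rk\mc L_x-\tau_{j+1}(x).
$$

If $u\in k^e$ and $\sum u_a\delta_a$ is tangent at $x$, then $\sum u_aT_a$ maps $\mc G_j(x)$ to zero in $S$. Thus this matrix has corank at least $\dim S$ along the hyperplane $\eta_x=0$, and $\eta_x^{\dim S}$ divides the reduction of $\Phi_j$. Since $x\notin Z_j$, that reduction is a non-zero multiple of $\prod\xi(x)^{\mu_\xi}$. So $\dim S\le\mu_\xi$ if $x\in X_\xi$, and $S=0$ if $x$ lies in no $X_\xi$. Summing over $x$ gives
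$$
\gamma\le\tau_{j+1}+\sum_\xi\mu_\xi\dens(X_\xi)+r\nu\varepsilon_j.
$$
Insert this and \eqref{lower} into \eqref{upper}, divide by $J$ and let $J\to\infty$. The torsion terms cancel, and we are left with
$$
\frac1\kappa\sum_\xi\mu_\xi\le\sum_\xi\mu_\xi\dens(X_\xi).
$$
The claim follows.
\end{proof}

\begin{Lemma}\label{integrable}
If $\dens(X_\xi)>0$, then $\ker\xi\subset\mc D$ is a small foliation.
\end{Lemma}

\begin{proof}
Let $\delta,\delta'\in\ker\xi$ be small. At all but $o(b)$ points of $X_\xi$ both are tangent, hence so is $[\delta,\delta']\in\mc D$. The small element $\xi([\delta,\delta'])$ thus vanishes on a set of positive density, so it is zero.
\end{proof}

\section{The directions of the branch locus}\label{sec:dir}

\noindent
To construct a full pair, we need to know that almost every branch point follows one of finitely many small directions. The underlying principle is the Gabber--Kashiwara theorem on the equidimensionality of characteristic varieties. In our situation there is a direct argument.

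\begin{Proposition}\label{web}
After replacing $W$ by a subspace of bounded codimension, the sets $X_\xi$ attached to the pair $(\Der(K/\CC),K)$ contain all but $o(b)$ branch points.
\end{Proposition}

\begin{proof}
{\sc Step 1: Choice of $W$.} The union $\mathbf N=\bigcup_j\mathbf N_j$ is a quotient of a free module of finite rank over the Noetherian ring $\mathbf D=\mathbf K[\partial_1,\dots,\partial_n]$. The kernel grows when $W$ shrinks. Choose a subspace of bounded codimension for which the kernel is maximal, and call it $W$ again.

We claim that $\mathbf N$ has no non-zero finite-dimensional submodule. Such a submodule would come from a submodule $N'\subseteq N$ contained in some $N_j$. If $N'$ meets $R/I$ in a non-zero module $N''$, then $\Hom_D(N'',K)$ has bounded dimension. A subspace of $W$ of bounded codimension then kills $N''$, contrary to maximality. Otherwise $N'$ maps isomorphically onto the simple module $\Lambda$ and splits \eqref{ext}, which is impossible. This proves the claim. In particular $\mu>0$.

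\smallskip
{\sc Step 2: An infinite-dimensional model.} We use the following remark twice. Let $\delta\in\sum\CC\partial_a$ be non-zero, and consider a $D$-module that is finitely generated over the principal ideal domain $K[\delta]$. Its $K[\delta]$-torsion submodule is finite-dimensional, and it is a $D$-submodule because $\delta$ commutes with the $\partial_a$. So if there is no non-zero finite-dimensional submodule, the module is free over $K[\delta]$.

Choose $\partial\in\sum\CC\partial_a$ on which no characteristic direction vanishes. Then $\mathbf N$ is finitely generated over $\mathbf K[\partial]$, hence free. The action of the $\partial_a$ on a basis, and the expressions of this basis and of a basis of $\mathbf E$ in terms of each other, are finitely many data subject to finitely many identities. For almost all $i$ they define a quotient $M$ of $P$ that is free of finite rank over $K[\partial]$.

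The kernel of $P\to M$ is generated in bounded order, so $M$ maps onto $N$. Let $\mc M_j\subset M_j$ be the images of $\mc P_j$ and of its generic fibre. For each fixed $j$ we have $M_j\cong N_j$. Finitely many generators of the annihilator of $\mathbf G$ also annihilate $\operatorname{gr}M$, so the projective support of $\operatorname{gr}M$ is contained in the set of characteristic directions. All this persists over a small extension, and we now make these directions rational.

\smallskip
{\sc Step 3: Discarding points.} For a branch point $x$ put $\mc M=\bigcup_j\mc M_{j,x}$. The graded $k[T_1,\dots,T_n]$-module $\operatorname{gr}\mc M\otimes_{\mc O_x}k$ is generated in degree zero. If it has Krull dimension at least $2$, then so has a cyclic submodule generated in degree zero, and its part of degree $j$ has dimension at least $j+1$. In that case $\tau_j(x)\ge j+1-\dim G_j$. Since $\sum_{j\le J}\tau_j=O(J)$, these points have density zero.

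\smallskip
{\sc Step 4: The remaining points.} Fix $i$ and a remaining branch point $x$, and localize at $x$. Constants may now depend on $i$ and $x$. The projective support of $\operatorname{gr}\mc M\otimes k$ is finite. Choose $\delta\in\sum\CC\partial_a$ whose symbol vanishes nowhere on it. By Nakayama's lemma, $\mc M_{j+1}=\delta\mc M_j+\mc M_j$ for large $j$. So $\mc M$ is finitely generated over $\mc O_x[\delta]$, and $M\cong K[\delta]^p$ for some $p$ by the remark in Step 2. After right multiplication by a power of $w$, this isomorphism carries $\mc M$ into $\mc O_x[\delta]^p$.

The elements of $M_j$ have degree at most $j+c_1$ in $\delta$. The leading forms of the elements of $\mc M$ generate a submodule of the Noetherian module $\mc O_x[T]^p$. Dividing by finitely many elements whose leading forms generate it, we see that every element of $\mc M$ of degree at most $j$ lies in $\mc M_{j+c_2}$. Therefore
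$$
\mc M\cap M_j\subseteq\mc M_{j+c_3}\qquad\text{for all }j.
$$

Suppose that $\eta_x$ is proportional to no $\xi(x)$. Then there is a form $f\in\mc O_x[T_1,\dots,T_n]$, of some degree $a$, that annihilates $\operatorname{gr}M$ and satisfies $f(\eta_x)\ne0$: take a power of a suitable product of linear forms. The operator $f(\partial_1,\dots,\partial_n)$ maps $M_j$ to $M_{j+a-1}$. Its $h$-th power therefore maps $\mc E_x$ into $\mc M_{h(a-1)+c_3}$, where ramified components have pole order at most $h(a-1)+c_3$. But $\mc E_x$ contains an element whose ramified component lies in $\mc L_x\setminus w\mc L_x$, and by \eqref{pole} its image has pole order exactly $ha$. For $h>c_3$ this is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Degree}}\label{sec:main}

\noindent
The plan is to apply Proposition \ref{count} repeatedly. Each application costs one dimension of the foliation and makes it tangent at a further proportion $1/\kappa$ of the branch points, so the process must stop in codimension at most $\kappa$.

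\begin{Theorem}\label{Curve}
Let $K=k(\Gamma)$ be as in Section \ref{sec:manin} and let $A/K$ be any abelian variety. Let $Y$ be the quotient of $A(\tilde K)\otimes\QQ$ by the span of the $k$-points of the $\tilde K/k$-trace of $A$. Consider one of the following cases:
\begin{enumerate}
\item $\kappa=2$, and $\mc R$ is the set of characters of $\Gal(K)$;
\item $\kappa=d(d-1)$ with $d\ge2$, and $\mc R$ is the set of irreducible constituents of permutation representations of degree at most $d$.
\end{enumerate}
Assume that each factor of $A$ has more than $\kappa$ moduli over $\CC$, or has $\kappa$ moduli and is defined over $k$. Then the multiplicities in $Y\otimes\CC$ of the $\rho\in\mc R$ are bounded.
\end{Theorem}

\begin{proof}
{\sc Step 1: Reduction to the setting of Section \ref{sec:jets}.} After a finite extension of $K$ we may assume that $A$ is semistable with connected algebraic monodromy group. We identify $Y$ with a Galois-stable complement of the trace in $A(\tilde K)\otimes\QQ$. Suppose that $\dim(Y\otimes\rho_i)^{\Gal(K)}\to\infty$, with $\rho_i\in\mc R$ of a fixed dimension $\nu$. The Ogg--Shafarevich bound
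$$
\dim(Y\otimes\rho)^{\Gal(K)}\le2\nu\dim A\cdot(2g(\Gamma)+|\Sigma|+b(\rho))
$$
shows that $b(\rho_i)\to\infty$.

If the rational Kummer class of a point vanishes, then a multiple of the point is infinitely divisible over a field finitely generated over $\CC$. As no factor of $A$ is defined over $\CC$, the point is torsion by the Lang--N\'eron theorem. Hence, for some irreducible quotient $V$ of $H_1(A,\CC)$, the rank of $c_V$ on $(Y\otimes\rho_i)^{\Gal(K)}$ is unbounded.

The group $\mathrm{Aut}(\CC)$ acts on the coefficients of $V$ and $\rho_i$, preserving this rank and the set $\mc R$. Not all conjugates of $V$ are unitary. Otherwise their isotypic components would add up to a rational local subsystem with finite monodromy, and $A$ would have a factor defined over $\CC$. So we may assume that $V$ is indefinite. Then $\bar V$ is indefinite too. By Lemma \ref{positive}, after passing to a subsequence and possibly applying complex conjugation, all $\rho_i$ satisfy \eqref{slope}. We can now choose $W_i$ as in Section \ref{sec:jets} and shrink it as in Proposition \ref{web}.

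\smallskip
{\sc Step 2: Choice of $\mc B$.} Let $\xi_1,\dots,\xi_q$ be the directions in Proposition \ref{web} for which $X_l=X_{\xi_l}$ has positive density. The $X_l$ contain all but $o(b)$ branch points. By Lemma \ref{integrable} the $\mc D_l=\ker\xi_l$ are small foliations, and by Lemma \ref{special} at most one of them is exceptional.

For $l\ne l'$ choose a small $\delta_{ll'}\in\mc D_{l'}\setminus\mc D_l$. Put
$$
Q_l=\prod_{l'\neq l}\delta_{ll'}^{\,r},\qquad c=(q-1)r.
$$
Let $\mc B$ be the bimodule generated by $1$ and all $\Delta Q_l$, where $\Delta$ is a monomial of degree at most $r$ in a small commuting basis of $\mc D_l$. It is spanned on the left by these operators and their iterated commutators with $t_1,\dots,t_n$. Outside $\Sigma$ the commutators do not enlarge $\mc N_0$.

Suppose that $\mc D_l$ is not exceptional. We claim that at all but $o(b)$ points $x\in X_l$ the ramified components of $\mc N_0$ generate $w^{-c}\mc L_x$. Each of the listed operators has at most $c$ factors that are not tangent at $x$, so these components lie in $w^{-c}\mc L_x$. Write
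$$
w^{-c}\mc L_x/w^{1-c}\mc L_x=\mc H(x)\otimes U',
$$
where $U'$ is spanned by the $w^{-\alpha-c}v$ with $\alpha>0$. No factor of $Q_l$ is tangent at $x$, so by \eqref{pole} the image of $Q_l\mc E_x$ in this space is $\omega(x)\otimes U'$.

The derivatives of $\omega$ of order at most $r$ along $\mc D_l$ span $H$. A determinant witnessing this is small, so they span $\mc H(x)$ outside a negligible set. The derivations in $\mc D_l$ are tangent at $x$ and act on $\mc H(x)\otimes U'$ by the Leibniz rule. Hence the $\Delta Q_l\mc E_x$ span $\mc H(x)\otimes U'$, and the claim follows from Nakayama's lemma.

\smallskip
{\sc Step 3: Shrinking the foliation.} Let $\mc D^0$ be the exceptional $\mc D_l$ if there is one, and $\Der(K/\CC)$ otherwise. By Step 2, the pair $(\mc D,\mc B)$ is full for every small foliation $\mc D\subseteq\mc D^0$. Let $\sigma(\mc D)$ be the density of the branch points transversal to $\mc D$. The inequality
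\begin{equation}\label{potential}
\operatorname{codim}\mc D+\lfloor\kappa\,\sigma(\mc D)\rfloor\le\kappa
\end{equation}
holds for $\mc D^0$, since $\sigma(\mc D^0)<1$ in the exceptional case.

Suppose that $\mc D$ satisfies \eqref{potential} and that $\mu>0$ for the pair $(\mc D,\mc B)$. Proposition \ref{count}(3) and Lemma \ref{integrable} give, over a small extension, a small foliation $\mc D'\subset\mc D$ of one dimension less with $\sigma(\mc D')\le\sigma(\mc D)-1/\kappa$. It satisfies \eqref{potential} again. After finitely many steps we reach a foliation $\mc D$ with $\operatorname{codim}\mc D\le\kappa$ and $\mu=0$. Then some $N_j$ is a $\mc D$-stable subspace of $N$ that has bounded dimension and contains $E$.

\smallskip
{\sc Step 4: Conclusion.} Fix $i$, and let $C$ be the algebraic closure of the field of constants of $\mc D$. It has transcendence degree at most $\kappa$ over $\CC$. Suppose that a factor of $A$ is defined over $C$. By hypothesis it then has exactly $\kappa$ moduli and is defined over $k$. So $C$ is its smallest algebraically closed field of definition, and $C\subseteq k$. Moreover $\mc D$ has codimension $\kappa$ and consists of all derivations that kill $C$, so it contains $\partial_1$. But every proper foliation in Step 3 is tangent at some branch point, and $\partial_1$ is tangent at none.

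Thus Proposition \ref{kernel} applies to \eqref{ext} and gives $\dim W\le\dim N_j+\kappa$. This contradicts $\dim W\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Degree}]
Multiplicities of characters and ranks in extensions of degree at most $d$ can only grow when $K$ is enlarged. Numbers of moduli do not change under extension of the constants. So we may assume that $k_0$ is algebraically closed.

The field $K$ and the variety $A$ descend to a countable algebraically closed field of constants, which we embed in $\CC$. Any finite extension of $K$, together with finitely many points of $A$, descends to a larger countable field of constants, and the embedding extends to that field. Hence we may assume that $k_0=\CC$.

For each factor of $A$ choose a transcendental element of its smallest algebraically closed field of definition. After a general $\CC$-linear change of a transcendence basis $t_1,\dots,t_n$ of $K$, the derivation $\partial_1$ kills none of these elements. Then no factor is defined over the algebraic closure $k$ of $\CC(t_2,\dots,t_n)$. So $Y=A(\tilde K)\otimes\QQ$ for the field $Kk$, and Theorem \ref{Curve} bounds the multiplicities. Finally, $\rk A(L)$ is a sum of at most $[L:K]$ multiplicities, one for each irreducible constituent of the permutation representation of $L/K$.
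\end{proof}

\section{Corollaries and Applications}\label{sec:app}

\subsection{Quadratic twists}

The rank of the twist of $A$ by a quadratic character is the multiplicity of that character. Theorem \ref{Main} therefore gives:

\begin{Corollary}
If each factor of $A/K$ has at least three moduli over $k_0$, then the quadratic twists of $A$ have bounded rank over $K$.
\end{Corollary}

For example, let $K=\QQ(a,b,c)$ or $K=\CC(a,b,c)$ be a rational function field. Then the Jacobians of the curves
$$
fy^2=x(x-1)(x-a)(x-b)(x-c),\qquad f\in K^\times,
$$
have bounded rank. Infinitely many of these twists have positive rank, as one sees from the points with $x\in K$, cf.~\cite{RW}. So the multiplicities in Theorem \ref{Main} need not vanish for almost all characters, as they do when the branch locus is fixed \cite{DT}.

\subsection{Isogeny factors of Jacobians}

For constant abelian varieties, Theorem \ref{Curve} limits how often a given factor can occur in a Jacobian, independently of the genus.

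\begin{Corollary}
Let $A$ be a simple complex abelian variety with $m\ge2$ moduli over $\QQ$.
\begin{enumerate}
\item There is a constant $c$ such that $\rk\Hom(J_X,A)\le c\deg\pi$ for every abelian cover $\pi\colon X\to\mathbb P^1$. In particular, $A$ occurs with bounded multiplicity as an isogeny factor of hyperelliptic Jacobians.
\item If $d(d-1)\le m$, then $\rk\Hom(J_X,A)$ is bounded on the curves $X$ of gonality at most $d$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Choose a transcendence basis of $\CC/\QQ$ containing elements $t_2,\dots,t_n$ such that $A$ is defined over the algebraic closure of $\QQ(t_2,\dots,t_n)$. The algebraic closure of the field generated by the other elements is isomorphic to $\CC$, and $A$ has $m$ moduli over it. So the original field $\CC$ can serve as $k$ in Theorem \ref{Curve}, with $\Gamma=\mathbb P^1$. It remains to note that $A(k(X))/A(k)\cong\Hom(J_X,A)$.
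\end{proof}

\subsection{Points on curves}

In \cite{FP} the Mordell--Lang conjecture turns many points on a curve into a large rank. Our rank bounds allow us to use its uniform version in the opposite direction.

\begin{Corollary}
Let $X/K$ be a smooth projective curve of genus at least two whose Jacobian satisfies the hypothesis of Theorem \ref{Main}. Then there is a constant $c$ such that $|X(L)|\le c^{[L:K]}$ for every finite abelian extension $L/K$.
\end{Corollary}

\begin{proof}
By \cite{GGK} there is a constant $c(g)$ with the following property in characteristic zero: a curve of genus $g\ge2$, embedded in its Jacobian by means of a point, meets a subgroup of rank $s$ in at most $c(g)^{1+s}$ points. If $X(L)\neq\emptyset$, apply this to $J_X(L)$ and use Theorem \ref{Main}.
\end{proof}

\end{document}
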